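\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qst}[thm]{Question}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lk}{\operatorname{lk}}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\title[Rational homology spheres with prescribed subcomplexes]{Rational homology spheres with prescribed subcomplexes and many $L^2$-Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite simplicial complex of dimension $d$. Using rational surgery, we show that $K$ is an induced subcomplex of a complex of dimension $d+3$ that is Gorenstein* over $\Q$.

We use this to disprove the Singer conjecture for right-angled Coxeter groups whose nerve is a rational homology sphere. For every $n\ge7$ we obtain a closed, nonpositively curved, cubical rational homology $n$-manifold whose $L^2$-Betti numbers are nonzero in all degrees $3,4,\ldots,n-3$.

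Finally, we show that every group with a finite $d$-dimensional classifying space is the fundamental group of a compact $(d+3)$-manifold with rationally acyclic universal cover. Avramidi proved this for duality groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a flag simplicial complex and let $W_L$ be the associated right-angled Coxeter group. Suppose that $L$ is a rational homology sphere of dimension $n-1$; in algebraic terms, $L$ is Gorenstein* over $\Q$. Then $W_L$ acts properly and cocompactly on a contractible rational homology $n$-manifold, and the Singer conjecture in this setting predicts that the $L^2$-Betti numbers of $W_L$ vanish outside degree $n/2$. Davis and Okun \cite{DO} proved this for $n\le4$. Its truth for all $n$ would imply the Charney--Davis conjecture for all flag Gorenstein* complexes, the form in which Stanley \cite{St2} poses it.

The main obstacle to finding a counterexample is that the van Kampen--Flores theorem severely restricts the subcomplexes of a sphere from the middle dimension on. There is no such restriction for algebras. Nagata's idealization $R\ltimes\omega_R$ makes any Artinian algebra $R$ a retract of a Gorenstein algebra, and raises the regularity only by one. Building on \cite{MSS}, McCullough and Seceleanu \cite{MS} used this to transfer several pathologies to quadratic Gorenstein algebras, and D'Al\`i and Venturello \cite{DV} applied it to Stanley--Reisner rings. However, an idealization is never reduced, so it is not the ring of a simplicial complex. Our first result, given in Section~\ref{s3}, is a substitute that stays among simplicial complexes. We build a manifold with corners, the cohomology of whose faces resembles $\Q[K]\ltimes\omega$, and deduce that every $d$-dimensional complex $K$ is an induced subcomplex of a rational homology sphere of dimension $d+3$. For genuine spheres one needs dimension $2d+1$.

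Our second result, in Section~\ref{s4}, is that the vanishing predicted above fails for every $n\ge7$, and can fail in all degrees from $3$ to $n-3$ at once. The closest earlier work is that of Avramidi \cite{Av}, who found closed manifolds with rationally acyclic universal cover and with $L^2$-homology outside the middle dimension. The idea that rational surgery evades the van Kampen obstruction in codimension three is his. His manifolds are only rationally aspherical, and his construction does not produce simplicial homology spheres or Coxeter groups. In another direction, Avramidi, Okun, and Schreve \cite{AOS1} disproved a mod $p$ version of the Singer conjecture for odd $p$. Our examples are singular, so they do not decide the conjecture when $L$ is a genuine sphere; see \cite{AOS2,AOS3} for recent progress on that case.

The third result concerns smooth manifolds. Avramidi's examples rest on his theorem that a finite type duality group of dimension $d>2$ is the fundamental group of a $(d+3)$-manifold with rationally acyclic universal cover. In Section~\ref{s5} we remove the duality hypothesis.

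\section{Background}\label{s2}

We fix notation and recall the results that we use. Simplicial complexes are finite and contain the empty face. Homology has rational coefficients unless we say otherwise, and {\em acyclic} means $\Q$-acyclic. A complex is {\em flag} if every set of pairwise adjacent vertices is a face. A complex $L$ of dimension $m$ is a {\em rational homology sphere}, or {\em Gorenstein*}, if the link of every face $\sigma$, including $\sigma=\emptyset$, has the homology of $S^{m-|\sigma|}$. A complex $K$ of dimension $d$ is {\em Cohen--Macaulay} if $\tilde H_j(\lk\sigma)=0$ for all $\sigma\in K$ and all $j\neq d-|\sigma|$. Such a complex is pure, and its faces with $d$ vertices are called {\em ridges}. We refer to \cite{St} for Stanley--Reisner rings.

Let $K$ be Cohen--Macaulay of dimension $d$, with ordered vertex set $V$. For $\sigma\in K$, let $C_\sigma$ be the subcomplex of the augmented cochain complex of $K$ spanned by the cochains $\mu^*$ with $\mu\supseteq\sigma$. It is a shift of the augmented cochain complex of $\lk\sigma$, so its only cohomology is
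\[
H_\sigma:=H^d(C_\sigma)\cong\tilde H^{d-|\sigma|}(\lk\sigma).
\]
This space is generated by the classes $F^*$ of the facets $F\supseteq\sigma$, with one relation $\delta\rho^*=0$ for each ridge $\rho\supseteq\sigma$. For $\tau\supseteq\sigma$, the inclusion $C_\tau\subseteq C_\sigma$ induces a map $H_\tau\to H_\sigma$. The duals of the $H_\sigma$ are the squarefree graded pieces $\omega_\sigma$ of the canonical module of $\Q[K]$; see \cite{Gr}.

Manifolds are smooth and compact, and {\em framed} means stably framed. We use manifolds with corners in the following standard form; see \cite{La}. Put
\[
Q_\sigma=\{x\in\R_{\ge0}^V\mid x_v=0\text{ for all }v\in\sigma\}.
\]
A {\em block} over $\sigma$ is a compact submanifold with corners $N\subset Q_\sigma\times\R_{\ge0}\times\R^s$, $s\gg0$, with a normal framing, such that $N$ and its framing are products near each face of the ambient space. The part of $N$ over $Q_\tau$, for $\tau\supseteq\sigma$, is a block over $\tau$. The part over $0\in\R_{\ge0}$ is the {\em free face} of $N$. Straightening angles turns $Q_\sigma$ into a half-space. Thus compatible blocks over all $\tau\supsetneq\sigma$ fit together to a framed manifold $P$, whose boundary is the union of their free faces. Conversely, a framed manifold $N$ whose boundary contains $P$ as a framed submanifold of codimension zero can be embedded as a block over $\sigma$ extending the given ones. Its free face is the closure of $\partial N\setminus P$.

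For a flag complex $L$, the group $W_L$ is generated by one involution for each vertex, with the relations that adjacent vertices commute. We write $b_q(L)$ for the $q$-th $L^2$-Betti number of $W_L$. The commutator subgroup of $W_L$ has finite index and is the fundamental group of a finite, nonpositively curved cube complex $X_L$, all of whose vertex links are $L$. So the $L^2$-Betti numbers of $X_L$ are a positive multiple of the $b_q(L)$. If $L$ is a rational homology $(n-1)$-sphere, then $X_L$ is a closed aspherical rational homology $n$-manifold. Parts (1)--(4) below are the basic tools of \cite{DO}, and part (5) is proved in \cite{AOS2}.

\begin{thm}[{\cite{DO,AOS2}}]\label{L2}
All complexes below are flag.
\begin{enumerate}
\item If $L$ is the union of induced subcomplexes $A$ and $B$, then
\[
-b_q(A\cap B)\le b_q(L)-b_q(A)-b_q(B)\le b_{q-1}(A\cap B).
\]
\item For a join, $b_q(A*B)=\sum_i b_i(A)\,b_{q-i}(B)$.
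\item A simplex with $r\ge0$ vertices has $b_0=2^{-r}$, and a set of three points has $b_1=1/2$. Their other $L^2$-Betti numbers vanish.
\item If $L$ is a rational homology $(n-1)$-sphere, then $b_q(L)=b_{n-q}(L)$.
\item If $B_j$ is the barycentric subdivision of the boundary of a $j$-simplex, then $b_q(B_j)=0$ for $q\neq j/2$.
\end{enumerate}
\end{thm}

\section{Every complex lies in a rational homology sphere in codimension three}\label{s3}

Given a Cohen--Macaulay complex $K$, we will construct a manifold with corners whose faces $E_\sigma$ are indexed by $K$ and satisfy
\[
H^*(E_\sigma)\cong\Q\ltimes\omega_\sigma,
\]
with $\omega_\sigma$ placed in degree $2$. The sphere is then obtained by joining each $\sigma$ to $E_\sigma$. We begin by realizing these idealizations functorially by spaces.

\begin{lem}\label{moore}
Fix $r\ge1$. There is a functor $Z$ from $\Q$-vector spaces of dimension at most $r$ to simply connected spaces such that $\tilde H_*(Z(H);\Z)$ is concentrated in degree $2$, where it is naturally isomorphic to $H$.
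\end{lem}

\begin{proof}
Let $BH$ be the bar construction of the additive group of $H$. For $i\ge1$ we have $H_i(BH;\Z)=\bigwedge^iH$, and multiplication by an integer $j$ on $H$ acts on this group by $j^i$. By Vandermonde's determinant, there are integers $a_1,\ldots,a_r$ such that $\sum_ja_jj^i$ is nonzero for $i=1$ and zero for $2\le i\le r$. Using the suspension coordinate, form the sum $\sum_ja_j\,\Sigma B(j)$. This is a self-map of the reduced suspension $\Sigma BH$ that commutes strictly with all maps induced by linear maps. Let $Z(H)$ be its mapping telescope.
\end{proof}

The next lemma is a rational version of the surgery of Kervaire and Milnor \cite{KM}, performed away from a given submanifold.

\begin{lem}\label{fill}
Let $Z=Z(H)$. Let $P$ be a connected framed manifold of dimension $m\ge5$ with $\tilde H^j(P)=0$ for $j\ne m-3$. Let $f:\partial P\to Z$ be a map such that the composite
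\[
H_3(P,\partial P)\to H_2(\partial P)\to H_2(Z)=H
\]
is an isomorphism. Then there is a simply connected framed manifold $E$ with boundary $\partial P$ such that $f$ extends over $E$ and the closed framed manifold $M=P\cup E$ has the homology of $S^m$.
\end{lem}

\begin{proof}
The reduced integral homology of $Z$ is rational, so its reduced framed bordism equals its reduced homology. This vanishes in degree $m-1$. Since $\partial P$ is a framed boundary, $f$ extends over some framed manifold $E$ with boundary $\partial P$. Add to $E$ a disjoint copy of $-(P\cup E)$, mapped to a point. Now $M=P\cup E$ is an oriented boundary, and it remains one after any surgery. All surgeries below are framed, take place in the interior of $E$, and carry $f$ along. After surgeries on $0$-spheres and circles, we may assume that $E$ is simply connected.

By excision and duality, $H_j(M,E)\cong H^{m-j}(P)$, which is zero for $j\neq3,m$. By hypothesis, $H_3(M,E)\to H_2(E)\to H$ is an isomorphism. Hence $f_*:H_*(E)\to H_*(Z)$ is surjective, and the sequence of the pair $(M,E)$ gives
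\begin{equation}\label{kernel}
H_{j+1}(f)\cong\ker\big(H_j(E)\to H_j(Z)\big)\cong H_j(M)\qquad\text{for }1\le j\le m-2.
\end{equation}
In particular $H_1(M)=0$. Suppose that $M$ does not have the homology of a sphere, and let $k>0$ be minimal with $H_k(M)\neq0$. Then $2\le k\le m/2$ by Poincar\'e duality. It suffices to lower $\dim H_k(M)$ while keeping $E$ simply connected and the lower homology of $M$ zero.

Choose a nonzero $x\in H_k(M)$. If $2k=m$, choose it with $x\cdot x=0$. This is automatic for $k$ odd. For $k$ even it is possible because the intersection form of a boundary has a half-dimensional isotropic subspace. By \eqref{kernel} and the rational relative Hurewicz theorem, a nonzero multiple of $x$ comes from some $\alpha\in\pi_{k+1}(f)$.

By \cite[Theorem 1.1]{Wall}, $\alpha$ determines a regular homotopy class of immersions of $S^k\times D^{m-k}$ in $E$, and we can do surgery on any embedding in that class. For $2k<m$ an embedding exists by general position. For $2k=m$ we have $k\ge3$, and the only obstruction is the self-intersection number \cite[Theorem 5.2]{Wall}. If $k$ is even, it vanishes because $x\cdot x=0$. If $k$ is odd, it lies in $\Z/2$ and vanishes after we replace $\alpha$ by $2\alpha$. So the surgery can be done. It keeps $E$ simply connected because $2\le k\le m-3$.

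Let $M_0$ be the complement in $M$ of the open surgery tube, and let $M'$ be the result of the surgery. The group $H_j(M,M_0)$ is $\Q$ for $j=m-k,m$ and zero otherwise. Since $x\neq0$, some class in $H_{m-k}(M)$ meets $x$ nontrivially. So $H_*(M)\to H_*(M,M_0)$ is onto and $H_*(M_0)\to H_*(M)$ is injective. Now $M'$ is obtained from $M_0$ by attaching a $(k+1)$-cell along a nonzero multiple of $x$, and then an $m$-cell. Hence $H_j(M')=0$ for $0<j<k$, and $\dim H_k(M')<\dim H_k(M)$.
\end{proof}

We now construct the manifold with corners.

\begin{prop}\label{blocks}
Let $K$ be a Cohen--Macaulay complex of dimension $d\ge0$. For each $\sigma\in K$ there are a block $N_\sigma$ over $\sigma$ of dimension $d+4-|\sigma|$, with free face $E_\sigma$, and a map $f_\sigma:E_\sigma\to Z(H_\sigma)$, with the following properties.
\begin{enumerate}
\item For $\tau\supseteq\sigma$, the part of $N_\sigma$ over $Q_\tau$ is $N_\tau$ if $\tau\in K$, and is empty otherwise.
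\item For $\sigma\subseteq\tau\in K$, the restriction of $f_\sigma$ to $E_\tau$ is $f_\tau$ followed by $Z(H_\tau)\to Z(H_\sigma)$.
\item $N_\sigma$ is acyclic and simply connected.
\item $f_\sigma$ induces an isomorphism on rational homology.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma~\ref{moore} with $r\ge\dim H_\sigma$ for all $\sigma$. Orient $Q_\sigma$ so that the vectors $-e_v$, $v\in\sigma$, in increasing order and followed by the orientation of $Q_\sigma$, give the standard orientation of $\R^V$. For a ridge $\rho$ and a facet $F\supset\rho$, the incidence number of $Q_F$ in $\partial Q_\rho$ is then the coefficient of $F^*$ in $\delta\rho^*$, up to a sign independent of $F$. These orientations and the framings orient all blocks and free faces.

We use induction on $e=d-|\sigma|=\dim\lk\sigma$. If $e=-1$, then $\sigma=F$ is a facet. Take $N_F=D^3$ and $E_F=S^2$, and let $f_F$ represent $F^*\in H_F=\pi_2(Z(H_F))$.

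Let $e\ge0$ and put $Z=Z(H_\sigma)$. The blocks $N_\tau$ with $\tau\supsetneq\sigma$ form a framed manifold $P$ of dimension $e+3$. It is covered by the $N_{\sigma\cup v}$. This cover has acyclic nonempty intersections and nerve $\lk\sigma$, so $P$ has the homology of $\lk\sigma$. Because $Z(-)$ is a functor, the maps $f_\tau$ combine to a map $f:\partial P\to Z$. The composite
\begin{equation}\label{meridians}
H_3(P,\partial P)\to H_2(\partial P)\to H_\sigma
\end{equation}
sends the class of the disc $N_F$ to $\pm F^*$, so it is surjective. For $e\ge1$ it is an isomorphism, since $H_3(P,\partial P)\cong H^e(P)$ has the same dimension as $H_\sigma$.

{\em Case $e=0$.} Here $P$ is a disjoint union of $3$-discs. Embed it in the boundary of $N_\sigma=D^4$ compatibly with orientations, and hence with framings. The complement $E_\sigma$ is a punctured $3$-sphere. The map $f$ extends over it because its oriented boundary spheres add up to $\pm\delta\sigma^*=0$ in $\pi_2(Z)=H_\sigma$.

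{\em Case $e=1$.} Here $P$ is orientable and consists of $4$-balls glued along $3$-discs in the pattern of the connected graph $\lk\sigma$. So it is a boundary connected sum of $\dim H_\sigma$ copies of $S^1\times D^3$. Embed it in the standard way in the boundary of $N_\sigma=D^5$. Since $\pi_1(SO(3))\to\pi_1(SO)$ is onto, we can match the framings by twisting the $1$-handles.

The complement $E_\sigma$ is a boundary connected sum of copies of $D^2\times S^2$. It is built from $\partial P$ by attaching one $2$-cell $D^2\times\mathrm{pt}$ for each summand, and one $4$-cell. The spheres $\mathrm{pt}\times S^2$ bound the cocores of the $1$-handles of $P$, so by \eqref{meridians} their images $a_i\in\pi_2(Z)$ form a basis. Extend $f$ over the $2$-cells, and let $o\in\pi_3(Z)$ be the obstruction on the $4$-cell. Changing the extension on the $i$-th $2$-cell by $y\in\pi_2(Z)$ changes $o$ by the Whitehead product $\pm[a_i,y]$, because the top cell of $S^2\times S^2$ is attached by the Whitehead product of the two factors. By \cite{Wh}, $\pi_3(Z)$ is the universal quadratic group $\Gamma(H_\sigma)\cong\operatorname{Sym}^2H_\sigma$, which is spanned by Whitehead products. Thus $o=\sum_i[a_i,y_i]$ for some $y_i$, and $f$ can be extended over $E_\sigma$.

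{\em Case $e\ge2$.} Let $M=P\cup E$ be given by Lemma~\ref{fill}. By induction the $N_\tau$ are simply connected and the $E_\tau$ are connected. So the map from $P$ to the nerve $\lk\sigma$ is an isomorphism on $\pi_1$, while $\partial P$ is connected and its map to the nerve is onto on $\pi_1$; see \cite{Bj}. Hence $\pi_1(\partial P)\to\pi_1(P)$ is onto, and $M$ is simply connected by van Kampen's theorem. Choose a disc $D$ in the interior of $E$ and deform $f$, relative to $\partial E$, to be constant on $D$. Put
\[
N_\sigma=(M\setminus\operatorname{int}D)\times[0,1],
\]
with $P$ lying in the bottom face. This manifold is framed, acyclic, and simply connected. Extend $f$ from $(E\setminus\operatorname{int}D)\times0$ to the rest of the free face by the constant map.

In all three cases we have (1), (2), and (3). The boundary of the acyclic manifold $N_\sigma$ has the homology of $S^{e+3}$, so Alexander duality gives $\tilde H_j(E_\sigma)\cong\tilde H^{e+2-j}(P)$. This vanishes for $j\ne2$ and has dimension $\dim H_\sigma$ for $j=2$. As \eqref{meridians} is surjective, (4) follows.
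\end{proof}

By (1), $E_\sigma=\bigcap_{v\in\sigma}E_v$ for nonempty $\sigma\in K$, this intersection is empty for $\sigma\notin K$, and $\partial E_\sigma=\bigcup_{\tau\supsetneq\sigma}E_\tau$. Choose a triangulation $T$ of $E_\emptyset$ in which all the $E_\sigma$ are subcomplexes, and let $T'$ be its barycentric subdivision. Our substitute for the idealization is the complex
\[
\tilde K=\{\sigma\sqcup\varphi\mid\sigma\in K,\ \varphi\text{ a possibly empty face of }T'\text{ lying in }E_\sigma\}.
\]

\begin{thm}\label{embed}
Let $K$ be a Cohen--Macaulay complex of dimension $d\ge0$. Then $\tilde K$ is a rational homology sphere of dimension $d+3$ that contains $K$ as an induced subcomplex. If $K$ is flag, so is $\tilde K$.

Consequently, every simplicial complex of dimension at most $d$ is an induced subcomplex of a rational homology sphere of dimension $d+3$.
\end{thm}

\begin{proof}
Since $\dim E_\sigma=d+3-|\sigma|$, the complex $\tilde K$ has dimension $d+3$. Its restriction to $V$ is $K$. Fix a face $\sigma\sqcup\varphi$. Filtering the augmented chain complex of its link by the number of vertices in $V$ gives a spectral sequence
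\[
\bigoplus_{\tau}\tilde H_q(\lk_{E_\tau}\varphi)\ \Longrightarrow\ \tilde H_{p+q}\big(\lk_{\tilde K}(\sigma\sqcup\varphi)\big),
\]
where $\tau$ runs over the faces of $K$ with $\tau\supseteq\sigma$, $|\tau\setminus\sigma|=p$, and $\varphi\subset E_\tau$.

Suppose $\varphi\neq\emptyset$, and let $\mu=\{v\mid\varphi\subset E_v\}\in K$. The sum is over $\sigma\subseteq\tau\subseteq\mu$. For $\tau\neq\mu$ the face $\varphi$ lies in the boundary of the manifold $E_\tau$, so its link there is acyclic. For $\tau=\mu$ it is an interior face, and its link has the homology of a sphere of dimension $d+3-|\mu|-|\varphi|$. So the link of $\sigma\sqcup\varphi$ has the homology of a sphere of dimension $d+3-|\sigma|-|\varphi|$, as required.

Suppose $\varphi=\emptyset$. By Proposition~\ref{blocks}(2) and (4), only the row $q=2$ is nonzero, and it is the complex $\bigoplus_{\tau\supseteq\sigma}H_\tau$ whose differential is the alternating sum of the maps $H_\tau\to H_{\tau\setminus v}$, $v\in\tau\setminus\sigma$. Replace each $H_\tau$ by its resolution $C_\tau$. The resulting double complex has a basis indexed by the pairs $\sigma\subseteq\tau\subseteq\mu\in K$, the pair $(\tau,\mu)$ having homological degree $|\tau\setminus\sigma|+d+1-|\mu|$. For fixed $\mu$ we get the augmented chain complex of the simplex on $\mu\setminus\sigma$, which is exact unless $\mu=\sigma$. So the row has one-dimensional homology, in degree $p=d+1-|\sigma|$. The link of $\sigma$ therefore has the homology of a sphere of dimension $d+3-|\sigma|$.

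Now let $K$ be flag and let $\sigma\sqcup\varphi$ be a set of pairwise adjacent vertices. Then $\sigma\in K$, the set $\varphi$ is a face of the flag complex $T'$, and its vertices lie in $E_v$ for all $v\in\sigma$. Since $E_\sigma$ is induced in $T'$, the face $\varphi$ lies in $E_\sigma$. So $\tilde K$ is flag.

Finally, let $X$ be any complex of dimension at most $d$. Let $K$ be the $d$-skeleton of the join of $X$ with a $d$-simplex. It is pure and contains $X$ as an induced subcomplex. The link of any face $\sigma$ with $|\sigma|\le d$ is the $(d-|\sigma|)$-skeleton of a cone. So $K$ is Cohen--Macaulay, and $X$ is an induced subcomplex of $\tilde K$.
\end{proof}

Dimension $d+1$ would not suffice, since a rational homology $2$-sphere is a sphere and contains only planar graphs. We do not know whether $d+2$ suffices.

\begin{eg}
Let $d\ge3$ and let $K$ be the join of $d+1$ sets of $r$ points. Over a field $k$ of characteristic $0$, the ring $k[\tilde K]$ is Gorenstein, is defined by quadratic monomials, and maps onto $k[K]$. For $j\le d+1$, the number $\dim k[K]_j$ is a polynomial of degree $j$ in $r$. So for large $r$ we have $\dim k[K]_{d+1}>(d+5)\dim k[K]_d$, and no $d+5$ linear forms generate $k[\tilde K]_{d+1}$. If $A$ is an Artinian reduction of $k[\tilde K]$, then no linear form maps $A_d$ onto $A_{d+1}$. As $A$ has socle degree $d+4$, no linear form is injective on $A_3$, however large $d$ is.

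The reader should note that this is incompatible with the Lefschetz statements in the preprints \cite{Adi,APP} in their full generality, which includes rational homology spheres. It does not conflict with the Lefschetz theorem for $\Z/2$-homology spheres \cite{KX}; rather, it shows that some links in $\tilde K$ have $2$-torsion in their homology.
\end{eg}

\section{The Singer conjecture fails for rational homology spheres}\label{s4}

We now turn to the following problem, which Davis and Okun \cite{DO} answered positively for $n\le4$.

\begin{qst}\label{singer}
Let $L$ be a flag rational homology sphere of dimension $n-1$. Is $b_q(L)=0$ for all $q\neq n/2$?
\end{qst}

The $L^2$-homology of an induced subcomplex need not survive in the ambient complex; for instance, all $L^2$-Betti numbers of a suspension vanish. We first show that it does survive in $\tilde K$ from the middle degree on.

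\begin{lem}\label{transfer}
Let $K$ be a flag Cohen--Macaulay complex of dimension $n-4\ge0$. Then $b_q(\tilde K)\ge b_q(K)$ for $q\ge n/2$, with equality for $q\ge n/2+1$.
\end{lem}

\begin{proof}
The vertices of $\tilde K$ outside $K$ are the barycenters of the simplices of $T$. Add them to $K$ one at a time, in order of increasing dimension. This gives induced subcomplexes $K=A_0\subset A_1\subset\cdots\subset A_t=\tilde K$.

Suppose that $A_i$ is obtained by adding the barycenter of a $j$-simplex $\rho$, and put $\mu=\{v\mid\rho\subset E_v\}$. The neighbors of the new vertex in $A_i$ are the vertices of $\mu$ and the barycenters of the proper faces of $\rho$. These faces all lie in $E_\mu$, so the link of the new vertex is the join of the simplex $\mu$ with $B_j$. Since $j\le n-1$, Theorem~\ref{L2}(2), (3), and (5) show that this link and the cone over it have $b_q=0$ for all $q\ge n/2$.

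As $A_i$ is flag, the cone is an induced subcomplex. Its union with $A_{i-1}$ is $A_i$, and its intersection with $A_{i-1}$ is the link. By Theorem~\ref{L2}(1), $b_q(A_i)\ge b_q(A_{i-1})$ for $q\ge n/2$, with equality when $q-1\ge n/2$.
\end{proof}

\begin{thm}\label{main}
Fix an integer $n\ge7$. There is a flag rational homology sphere $L$ of dimension $n-1$ such that
\[
b_q(L)\ge2^{3-n}\qquad\text{for all }3\le q\le n-3.
\]
In particular,
\begin{itemize}
\item the answer to Question~\ref{singer} is negative for every $n\ge7$, and
\item $X_L$ is a closed, nonpositively curved, cubical rational homology $n$-manifold with nonzero $L^2$-Betti numbers in all degrees from $3$ to $n-3$.
\end{itemize}
\end{thm}

\begin{proof}
For each integer $q$ with $n/2\le q\le n-3$, let $K_q$ be the join of $q$ sets of three points and a simplex with $n-3-q$ vertices. This complex is flag and Cohen--Macaulay of dimension $n-4$, and $b_q(K_q)=2^{3-n}$ by Theorem~\ref{L2}(2) and (3).

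Choose one facet in each $K_q$, and let $K$ be obtained by identifying these facets. Then $K$ is flag. It is Cohen--Macaulay by the depth lemma, since the pieces and their common intersection are Cohen--Macaulay of the same dimension. By Theorem~\ref{L2}(1) and (3), $b_q(K)\ge2^{3-n}$ for $n/2\le q\le n-3$.

Set $L=\tilde K$. By Theorem~\ref{embed}, it is a flag rational homology $(n-1)$-sphere. Lemma~\ref{transfer} gives the bound for $n/2\le q\le n-3$, and Theorem~\ref{L2}(4) gives it in the remaining degrees.
\end{proof}

Theorem~\ref{L2}(5) is itself a case of Question~\ref{singer}. So it is needed only to control the dimension and the degrees, and not to conclude that the question has a negative answer. The cases $n=5,6$ remain open.

\begin{eg}
For $n=7$, the complex $K$ is the join of four sets of three points, and $\tilde K$ is a flag rational homology $6$-sphere with $b_3=b_4\ge1/16$. The Singer conjecture predicts that all of its $L^2$-Betti numbers vanish.

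For $n=8$, let $K$ instead be the join of five sets of three points. By Lemma~\ref{transfer}, $\tilde K$ has $b_3=b_5=1/32$, and $b_q=0$ for $q\neq3,4,5$. The orbifold Euler characteristic of $W_{\tilde K}$ is thus $b_4-1/16$. Our construction gives no upper bound on $b_4$, so we make no claim about the Charney--Davis conjecture itself.
\end{eg}

\section{Rational manifold models for arbitrary groups of finite type}\label{s5}

A product of $d$ nonabelian free groups has a $d$-dimensional classifying space, but it cannot act properly on a contractible manifold of dimension less than $2d$ \cite{BKK}. Avramidi \cite{Av} showed that for this group, and for all duality groups of finite type and dimension $d>2$, dimension $d+3$ is enough if the manifold need only be rationally acyclic. The blocks of Section~\ref{s3} are built one face at a time, so they require no global hypothesis on the group.

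\begin{thm}
Let $X$ be a finite connected simplicial complex of dimension $d$. There is a compact framed $(d+3)$-manifold $P$, possibly with boundary, such that $\pi_1(P)\cong\pi_1(X)$ and the universal covers of $P$ and $X$ have the same rational homology. In particular, every group with a finite $d$-dimensional classifying space is the fundamental group of a compact $(d+3)$-manifold with rationally acyclic universal cover.
\end{thm}

\begin{proof}
As in the proof of Theorem~\ref{embed}, $X$ is an induced subcomplex of a Cohen--Macaulay complex $K$ of dimension $d$. Apply Proposition~\ref{blocks} to $K$, and let $P$ be the union of the faces $N_v$ of $N_\emptyset$ over all vertices $v$ of $X$. After straightening angles, $P$ is a compact submanifold of codimension zero in $\partial N_\emptyset$, so it is a framed $(d+3)$-manifold.

Since $X$ is induced, it is the nerve of the cover of $P$ by the $N_v$. The nonempty intersections $N_\sigma$ are simply connected, so the map from $P$ to the nerve is an isomorphism on $\pi_1$ \cite{Bj}. The universal cover of $P$ is then covered by the lifts of the $N_v$, and the nerve of this cover is the universal cover of $X$. Each nonempty intersection is a copy of some $N_\sigma$, and hence is acyclic. The Mayer--Vietoris spectral sequence now shows that the two universal covers have the same rational homology.
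\end{proof}

\begin{thebibliography}{99}

\bibitem{Adi} K. Adiprasito, {\em Combinatorial Lefschetz theorems beyond positivity}, arXiv:1812.10454.

\bibitem{APP} K. Adiprasito, S. A. Papadakis, and V. Petrotou, {\em Anisotropy, biased pairings, and the Lefschetz property for pseudomanifolds and cycles}, arXiv:2101.07245.

\bibitem{Av} G. Avramidi, {\em Rational manifold models for duality groups}, Geom. Funct. Anal. 28 (2018).

\bibitem{AOS1} G. Avramidi, B. Okun, and K. Schreve, {\em Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. 226 (2021).

\bibitem{AOS2} G. Avramidi, B. Okun, and K. Schreve, {\em Edge subdivisions, the $L^2$-homology of right-angled Coxeter groups, and the Singer Conjecture}, arXiv preprint (2024).

\bibitem{AOS3} G. Avramidi, B. Okun, and K. Schreve, {\em Reflections on branched covers}, arXiv:2610.02723.

\bibitem{BKK} M. Bestvina, M. Kapovich, and B. Kleiner, {\em Van Kampen's embedding obstruction for discrete groups}, Invent. Math. 150 (2002).

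\bibitem{Bj} A. Bj\"orner, {\em Nerves, fibers and homotopy groups}, J. Combin. Theory Ser. A 102 (2003).

\bibitem{DV} A. D'Al\`i and L. Venturello, {\em Koszul Gorenstein algebras from Cohen--Macaulay simplicial complexes}, Int. Math. Res. Not. (2023).

\bibitem{DO} M. W. Davis and B. Okun, {\em Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups}, Geom. Topol. 5 (2001).

\bibitem{Gr} H.-G. Gr\"abe, {\em The canonical module of a Stanley--Reisner ring}, J. Algebra 86 (1984).

\bibitem{KX} K. Karu and E. Xiao, {\em On the anisotropy theorem of Papadakis and Petrotou}, Algebr. Comb. 6 (2023).

\bibitem{KM} M. Kervaire and J. Milnor, {\em Groups of homotopy spheres I}, Ann. of Math. 77 (1963).

\bibitem{La} G. Laures, {\em On cobordism of manifolds with corners}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem{MSS} M. Mastroeni, H. Schenck, and M. Stillman, {\em Quadratic Gorenstein rings and the Koszul property I}, Trans. Amer. Math. Soc. 374 (2021).

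\bibitem{MS} J. McCullough and A. Seceleanu, {\em Quadratic Gorenstein algebras with many surprising properties}, Arch. Math. 115 (2020).

\bibitem{St} R. P. Stanley, {\em Combinatorics and Commutative Algebra}, 2nd ed., Birkh\"auser, 1996.

\bibitem{St2} R. P. Stanley, {\em Positivity problems and conjectures in algebraic combinatorics}, in Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000.

\bibitem{Wall} C. T. C. Wall, {\em Surgery on Compact Manifolds}, 2nd ed., Amer. Math. Soc., 1999.

\bibitem{Wh} J. H. C. Whitehead, {\em A certain exact sequence}, Ann. of Math. 52 (1950).

\end{thebibliography}

\end{document}
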